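\documentclass{article}
\usepackage{fullpage}
\usepackage{amsthm, amsfonts, amssymb, amsmath}
\usepackage{algorithm}
\usepackage{algpseudocode}
\algtext*{EndWhile}
\usepackage[colorlinks = true, citecolor = blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\cost}{\mathrm{cost}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}

\title{Approximating Unrelated Machine Weighted Completion Time\\ Using Random Even Subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the minimization of total weighted completion time on unrelated machines. Li (SODA 2025) gave a $(1.36+\epsilon)$-approximation for this problem, and Tong and Xu recently sharpened the analysis of that algorithm to $1.3168+\epsilon$. Both proofs end with a numerical certificate that is checked by a computer.

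We give a short proof, checkable by hand, of a $(9/7+\epsilon)$-approximation. As $9/7<1.2858$, it implies both results. We round the same configuration LP, but with a procedure that needs no job classes, random shifts or groups. In each iteration, every job selects a random even subset of its fractional edges, every machine pairs up its selected edges consecutively, and paired edges move in opposite directions. Under this rule, a whole prefix of the jobs on a machine accumulates variance only as fast as a single edge does. The approximation ratio follows from one martingale estimate and one completion of a square.
\end{abstract}

\section{Introduction}

An instance of the unrelated machine weighted completion time problem consists of a set $J$ of $n$ jobs and a set $M$ of $m$ machines. Job $j$ has a weight $w_j>0$ and takes time $p_{ij}\in(0,\infty]$ on machine $i$. We must assign every job to a machine and sequence each machine so that $\sum_j w_jC_j$ is minimized, where $C_j$ is the time at which $j$ finishes. We assume that the finite input numbers are rational and that the optimum value $\opt$ is finite. By Smith's rule \cite{Smi56}, machine $i$ should run its jobs in non-decreasing order of $p_{ij}/w_j$, so only the assignment has to be found. If $i$ receives the set $f$ of jobs, then it contributes
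\begin{align}
\cost_i(f)=\sum_{j\in f}p_{ij}w_j+\sum_{\{j,j'\}\subseteq f:\,j\neq j'}\min\{p_{ij}w_{j'},\,p_{ij'}w_j\}. \label{equ:cost}
\end{align}

The problem is APX-hard \cite{HSW01}. Rounding a suitable relaxation independently for each job gives the ratio $1.5$ \cite{SS99,Sku01,SS02}. Bansal, Srinivasan and Svensson \cite{BSS16} were the first to go below $1.5$, by forming groups of jobs on each machine and creating strong negative correlation inside the groups. Later work along these lines reached $1.5-1/6000$ \cite{Li20}, $1.488$ \cite{IS20}, $1.45$ \cite{IL23}, $1.4$ \cite{Har24} and $1.387$ \cite{HLRV26}.

Li \cite{Li25} obtained the ratio $1.36+\epsilon$ by exploiting that the weight of a job is the same on all machines. That algorithm splits the jobs into randomly shifted geometric classes, marks some edges for each machine and class, and rounds along cycles and special paths of marked edges. Its analysis leads to three mathematical programs, two of which are bounded by a computer check of $29$ cases on each of ten intervals. Tong and Xu \cite{TX26} kept this algorithm, with a different class ratio, and averaged over the shift more carefully. Their ratio of $1.3168+\epsilon$ is the best previous one that we know of. It rests on a certificate with $232$ cells, verified with interval arithmetic.

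\subsection{Our Results}

We replace the rounding procedure by a simpler one, for which the analysis needs no computer.

\begin{theorem}\label{thm:main}
For every constant $\epsilon>0$, a randomized polynomial time algorithm finds a schedule on unrelated machines whose expected total weighted completion time is at most $(9/7+\epsilon)\cdot\opt$.
\end{theorem}

Since $9/7<1.3168<1.36$, the main theorems of \cite{Li25} and \cite{TX26} follow. Besides Smith's rule and textbook facts about bounded martingales, we use one outside result: the configuration LP can be solved to any constant accuracy \cite{SW13}. Both earlier proofs use this result too.

\subsection{Overview of Our Algorithm and Analysis}

The LP assigns a fraction $z_{ij}$ of job $j$ to machine $i$, and we call $z_{ij}w_j$ the volume of the edge $ij$. Rounding must bring this volume to $0$ or $w_j$. Each machine lists the jobs in reverse Smith order. If the rounding preserves marginals, then its expected cost is determined by the variances of the final volumes of the prefixes of these lists. Our task is to keep all of these variances small.

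We let the volumes perform random walks. In one iteration, each fractional edge moves by $\pm\delta$ with probability $1/2$. A machine gives opposite signs to consecutive pairs of its moving edges. Hence a prefix changes only if it contains an odd number of moving edges, and then only by $\pm\delta$. This also has probability $1/2$. So while a prefix has $r\ge1$ fractional edges, it gains only a $1/r$ fraction of the variance that its edges gain in total.

This is a large saving as long as $r\ge4$. To bound the variance gained afterwards, we look at the first moments when $r\le3$, $r\le2$ and $r\le1$. An edge of volume $v$ and weight $w$ has $v(w-v)$ variance still to gain, which is at most a linear function of $v$ plus a constant. The linear part is handled by the martingale property, and the constant is paid by at most three edges.

\subsection{Other Related Work}

Several ingredients of the proof are borrowed. From Li \cite{Li25} we take the use of the configuration LP, the idea of letting weights play the role of sizes, and the idea of shifting volume between edges. The reduction to prefixes appears in \cite{BSS16,Li25}. Rounding by mean-zero alternating updates is the method of dependent rounding \cite{GKPS06,KMPS09}. Doerr, Friedrich, Klein and Osbild \cite{DFKO06} pair consecutive entries and alternate signs to control prefix sums in bitwise matrix rounding. Our selection rule is modeled on the well-known fact that a uniformly random even subgraph contains each non-bridge edge with probability $1/2$; see for example \cite{PT11}. Finally, Tong and Xu \cite{TX26} also replace squares by tangent lines, and they bound the LP cost through the squared distance of a configuration's load from a fixed level, as we do in Section~\ref{sec:ratio}. Our contribution is the rounding procedure that combines random even subsets with consecutive pairing, together with its variance bound (Lemma~\ref{lemma:variance}).

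When all jobs have the same Smith ratio, Kalaitzis, Svensson and Tarnawski \cite{KST17} achieve the ratio $\frac{1+\sqrt2}{2}+\epsilon$. Feng, Hu and Li \cite{FHL26} gave a simpler analysis for that case.
\medskip

\noindent{\bf Organization}\ \ Section~\ref{sec:alg} presents the algorithm. Section~\ref{sec:bound} writes the cost of a machine in terms of prefixes and bounds the variance of a prefix. Section~\ref{sec:ratio} compares this bound with the LP and proves Theorem~\ref{thm:main}. Section~\ref{sec:discuss} lists open questions.

\section{Iterative Rounding with Random Even Subsets}\label{sec:alg}

\subsection{Lists and Prefixes}

Let $J_i:=\{j\in J:p_{ij}<\infty\}$. An \emph{edge} is a pair $ij$ with $j\in J_i$. The \emph{list} of machine $i$ consists of the jobs of $J_i$ in non-increasing order of $p_{ij}/w_j$, with ties broken once and for all. Thus it is optimal for $i$ to run its jobs in the reverse order of its list. A \emph{prefix} of $i$ is a non-empty initial segment $P\subseteq J_i$ of the list, and the edges of this prefix are the edges $ij$ with $j\in P$. We write $w(S):=\sum_{j\in S}w_j$ and $(a)_+:=\max\{a,0\}$.

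\subsection{Configuration LP}

The LP has a variable $y_{if}\ge0$ for each machine $i$ and each set $f\subseteq J_i$:
\begin{align*}
\min\ \sum_{i,f}y_{if}\cdot\cost_i(f)\qquad\text{s.t.}\qquad
\sum_f y_{if}=1\quad\forall i\in M,\qquad
\sum_{i}\sum_{f\ni j}y_{if}=1\quad\forall j\in J.
\end{align*}
An optimum assignment gives a feasible solution, so the LP value is at most $\opt$.

\begin{theorem}[Sviridenko and Wiese \cite{SW13}]\label{thm:LP}
For every constant $\eta>0$, one can compute in polynomial time the non-zero entries of a feasible solution to this LP whose cost is at most $1+\eta$ times the LP value.
\end{theorem}

We fix such a solution $y$ and let $z_{ij}:=\sum_{f\ni j}y_{if}$. Then $\sum_i z_{ij}=1$ for every job $j$.

\subsection{Iterative Rounding}

Algorithm~\ref{alg:round} maintains a \emph{volume} $v_{ij}$ for each edge $ij$. The edge is \emph{fractional} if $0<v_{ij}<w_j$.

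\begin{algorithm}[h]
\caption{Rounding with Random Even Subsets}\label{alg:round}
\begin{algorithmic}[1]
\State $v_{ij}\gets z_{ij}w_j$ for every edge $ij$
\While{there is a fractional edge}
\State $\delta\gets$ the minimum of $\min\{v_{ij},\,w_j-v_{ij}\}$ over all fractional edges $ij$ \label{step:delta}
\State each job independently \emph{selects} a uniformly random even-size subset of its fractional edges \label{step:select}
\State each job splits its selected edges into pairs arbitrarily
\State each machine pairs its selected edges in list order: first with second, third with fourth, and so on
\State give each selected edge $e$ a sign $s_e\in\{-1,+1\}$, so that paired edges have opposite signs \label{step:sign}
\State toss one fair coin, and on heads reverse all the signs \label{step:flip}
\State $v_e\gets v_e+s_e\delta$ for every selected edge $e$
\EndWhile
\State assign each job $j$ to the machine $i$ with $v_{ij}=w_j$
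\end{algorithmic}
\end{algorithm}

The subset in Step~\ref{step:select} may be empty. A job can sample it by tossing a fair coin for each of its fractional edges but one, and using the remaining edge to make the size even. If a machine has an odd number of selected edges, it leaves the last one unpaired.

The signs in Step~\ref{step:sign} exist and are easy to find. Indeed, view the selected edges as the vertices of a graph. The pairs formed by jobs are a matching on these vertices, and so are the pairs formed by machines. A union of two matchings has no odd cycle, so it can be $2$-colored.

\subsection{Helper Lemmas}

\begin{claim}\label{claim:invariant}
After any number of iterations, $0\le v_{ij}\le w_j$ for every edge $ij$, and $\sum_i v_{ij}=w_j$ for every job $j$. Once an edge is not fractional, its volume never changes.
\end{claim}
\begin{proof}
The bounds and the equality hold initially. The bounds are kept by the choice of $\delta$. The equality is kept because the selected edges of a job come in pairs of opposite signs. Only fractional edges are ever selected.
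\end{proof}

The next lemma is the reason for the design of the algorithm.

\begin{lemma}\label{lemma:step}
Condition on the history before some iteration. In this iteration, each of the following quantities changes by $0$, $+\delta$ and $-\delta$ with probabilities $\frac12$, $\frac14$ and $\frac14$ respectively:
\begin{enumerate}
\item[(a)] the volume of any fractional edge;
\item[(b)] the total volume of the edges of any prefix that has at least one fractional edge.
\end{enumerate}
\end{lemma}
\begin{proof}
No job $j$ has exactly one fractional edge, since its volumes sum to $w_j$ and each non-fractional one is $0$ or $w_j$. In a set of size at least two, every element lies in exactly half of the even-size subsets. So every fractional edge is selected with probability $\frac12$. Given all the selections, Step~\ref{step:flip} makes the sign of any one selected edge uniformly random. This proves (a).

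The fractional edges of a prefix belong to distinct jobs, so they are selected independently. Hence the number of selected edges in the prefix is odd with probability $\frac12$. These edges come first among the selected edges of the machine. If their number is even, they are paired with each other and their changes cancel. If it is odd, all the changes cancel except that of the last one, which is $\pm\delta$ with a uniformly random sign. This proves (b).
\end{proof}

\subsection{Algorithm~\ref{alg:round} Returns an Assignment with the Right Marginals}

\begin{lemma}\label{lemma:terminate}
The expected number of iterations is at most $4mn$. The algorithm assigns every job to exactly one machine, and it assigns $j$ to $i$ with probability $z_{ij}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lemma:step}(a), an edge attaining the minimum in Step~\ref{step:delta} stops being fractional in that iteration with probability at least $\frac14$. So the expected wait for the number of fractional edges to drop is at most $4$ iterations, and it can drop at most $mn$ times. At the end, Claim~\ref{claim:invariant} shows that each job $j$ has one edge of volume $w_j$ and that its other edges have volume $0$. Finally, $v_{ij}$ is a bounded martingale by Lemma~\ref{lemma:step}(a), so its final value has expectation $z_{ij}w_j$.
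\end{proof}

\section{An Upper Bound for Each Prefix of Machine $i$}\label{sec:bound}

Fix a machine $i$. We first express its cost in terms of prefixes. For a set $S$ of jobs, let
\[
g(S):=w(S)^2+\sum_{j\in S}w_j^2 .
\]

\begin{lemma}\label{lemma:prefix}
There are numbers $c_P\ge0$, one for each prefix $P$ of $i$, such that $\cost_i(f)=\sum_P c_P\cdot g(f\cap P)$ for every $f\subseteq J_i$.
\end{lemma}
\begin{proof}
Name the jobs of $J_i$ as $1,\dots,N$ in list order. Let $\sigma_j:=p_{ij}/w_j$ and $\sigma_{N+1}:=0$, so that $\sigma_1\ge\dots\ge\sigma_{N+1}$. When $f$ is run in reverse list order, $p_{ij}$ counts towards the completion times of exactly the jobs $j'\le j$ in $f$. Therefore
\begin{align*}
\cost_i(f)=\sum_{\substack{j,j'\in f\\ j'\le j}}\sigma_jw_jw_{j'}
=\sum_{\ell=1}^N(\sigma_\ell-\sigma_{\ell+1})\sum_{\substack{j,j'\in f\\ j'\le j\le \ell}}w_jw_{j'}
=\sum_{\ell=1}^N\frac{\sigma_\ell-\sigma_{\ell+1}}{2}\cdot g\big(f\cap\{1,\dots,\ell\}\big).
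\end{align*}
The coefficients are non-negative and do not depend on $f$.
\end{proof}

Now also fix a prefix $P$ of $i$. Let $S$ be the set of jobs of $P$ that the algorithm assigns to $i$, and let $W:=w(S)$. The marginals determine every part of $\E[g(S)]$ except for the variance of $W$, which we now bound.

\begin{lemma}\label{lemma:variance}
For every $\mu\ge0$,
\[
\Var[W]\ \le\ \frac{\mu^2}{2}+\sum_{j\in P}z_{ij}w_j\cdot\max\Big\{\frac{w_j}{4},\ w_j-\mu\Big\}.
\]
\end{lemma}
\begin{proof}
For $t\ge0$, let $v_j^t$ be the volume of $ij$ after $t$ iterations. Let $r_t$ be the number of fractional edges of $P$ at that time, and let $\delta_t$ be the step size of the next iteration. After termination, we keep the volumes fixed and set $\delta_t=0$. The sequence $r_t$ is non-increasing and almost surely reaches $0$.

By Lemma~\ref{lemma:step}(b), $\sum_{j\in P}v_j^t$ is a bounded martingale. It starts at a constant and ends at $W$. Its increment after time $t$ has conditional variance $\delta_t^2/2$ if $r_t\ge1$, and is zero otherwise. Martingale increments are uncorrelated, so
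\begin{align}
\Var[W]=\E\Big[\sum_{t:\,r_t\ge1}\frac{\delta_t^2}{2}\Big]. \label{equ:var}
\end{align}

We compare this with the total variance that the individual edges gain once at most $k$ of them are fractional. For all integers $k\ge1$ and reals $\lambda\ge0$, we claim that
\begin{align}
A_k:=\E\Big[\sum_{t:\,r_t\le k}r_t\cdot\frac{\delta_t^2}{2}\Big]\ \le\ \frac{k\lambda^2}{4}+\sum_{j\in P}z_{ij}w_j(w_j-\lambda)_+. \label{equ:tail}
\end{align}
To prove this, let $\Phi_t:=\sum_{j\in P}v_j^t(w_j-v_j^t)$, and let $\tau$ be the first time $t$ with $r_t\le k$. The sum defining $A_k$ is over all $t\ge\tau$. Adding a mean-zero random variable to $v$ lowers the expectation of $v(w_j-v)$ by the variance of that variable. So by Lemma~\ref{lemma:step}(a), the expectation of $\Phi_t-\Phi_{t+1}$ given the first $t$ iterations is $r_t\delta_t^2/2$. These iterations also determine whether $t\ge\tau$. Since $\Phi_t$ is bounded and eventually $0$, summing over $t\geq\tau$ gives $A_k=\E[\Phi_\tau]$.

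For every $v\ge0$ we have
\[
v(w_j-v)=v(\lambda-v)+v(w_j-\lambda)\le\frac{\lambda^2}{4}+v(w_j-\lambda)_+ .
\]
At most $k$ terms of $\Phi_\tau$ are non-zero, and thus $\Phi_\tau\le k\lambda^2/4+\sum_{j\in P}v_j^\tau(w_j-\lambda)_+$. Optional stopping for the bounded martingale $v_j^t$ gives $\E[v_j^\tau]=z_{ij}w_j$, which proves \eqref{equ:tail}.

Every integer $r\ge1$ satisfies
\[
1\ \le\ r\cdot\Big(\frac12\,\one[r\le1]+\frac16\,\one[r\le2]+\frac1{12}\,\one[r\le3]+\frac14\Big),
\]
because the factor in parentheses equals $1/\min\{r,4\}$. As $r_t\le n$ always holds, \eqref{equ:var} now gives
\[
\Var[W]\le\frac12A_1+\frac16A_2+\frac1{12}A_3+\frac14A_n .
\]
We bound $A_1$, $A_2$ and $A_3$ by \eqref{equ:tail} with $\lambda=4\mu/3$, and $A_n$ by \eqref{equ:tail} with $\lambda=0$. This yields
\[
\Var[W]\le\Big(\frac12+\frac26+\frac3{12}\Big)\cdot\frac{4\mu^2}{9}+\sum_{j\in P}z_{ij}w_j\Big(\frac34\Big(w_j-\frac{4\mu}{3}\Big)_++\frac{w_j}{4}\Big).
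\]
The first term is $13\mu^2/27\le\mu^2/2$, and the factor multiplying $z_{ij}w_j$ equals $\max\{w_j/4,\,w_j-\mu\}$.
\end{proof}

\section{Analyzing Approximation Ratio by Hand}\label{sec:ratio}

We keep $i$, $P$, $S$ and $W$ as above, and compare $\E[g(S)]$ with its counterpart in the LP.

\begin{lemma}\label{lemma:ratio}
We have $\displaystyle \E[g(S)]\le\frac97\sum_f y_{if}\cdot g(f\cap P)$.
\end{lemma}
\begin{proof}
Draw a set $f$ with probability $y_{if}$, and let $T:=f\cap P$ and $Y:=w(T)$. Each $j\in P$ lies in $T$ with probability $z_{ij}$, and by Lemma~\ref{lemma:terminate} the same is true for $S$. Define
\[
L:=\sum_{j\in P}z_{ij}w_j=\E[W]=\E[Y],\qquad Q:=\sum_{j\in P}z_{ij}w_j^2,\qquad F:=\E[Y^2].
\]
Then $\E[g(S)]=Q+L^2+\Var[W]$ and $\sum_f y_{if}\cdot g(f\cap P)=Q+F$.

Every $j\in T$ has $w_j\le Y$. Since $\frac14\le\frac27$, it follows that
\[
\max\Big\{\frac{w_j}{4},\ w_j-\frac23L\Big\}\le\frac27w_j+\Big(\frac57Y-\frac23L\Big)_+ .
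\]
We multiply this by $w_j$, sum over $j\in T$ and take expectations. The left side becomes the sum in Lemma~\ref{lemma:variance} for $\mu=\frac23L$. Hence
\begin{align}
\Var[W]\le\frac29L^2+\frac27Q+\E\Big[\Big(\frac57Y^2-\frac23LY\Big)_+\Big]. \label{equ:var-Y}
\end{align}
By the identity
\[
\frac57Y^2-\frac23LY=\frac97\Big(Y-\frac79L\Big)^2-\frac47\Big(Y-\frac76L\Big)^2,
\]
the last term of \eqref{equ:var-Y} is at most $\frac97\E\big[(Y-\frac79L)^2\big]=\frac97F-\frac{11}{9}L^2$. Therefore
\[
\E[g(S)]\le Q+L^2+\frac29L^2+\frac27Q+\frac97F-\frac{11}9L^2=\frac97(Q+F). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:LP} with $\eta=\epsilon/3$ and run Algorithm~\ref{alg:round}. Multiply the inequality of Lemma~\ref{lemma:ratio} by $c_P$ and sum over all machines and their prefixes. By Lemma~\ref{lemma:prefix}, the expected cost of the schedule is at most $\frac97\sum_{i,f}y_{if}\cdot\cost_i(f)\le\frac97(1+\eta)\,\opt$.

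Let $D$ be the least common denominator of the weights and the initial volumes. All volumes remain multiples of $1/D$, so each iteration takes polynomial time. By Lemma~\ref{lemma:terminate}, the expected running time is polynomial.

To make the running time polynomial in the worst case, we abandon the rounding if it has not finished after $\lceil4mn^2/\eta\rceil$ iterations. By Markov's inequality, this happens with probability at most $\eta/n$. In that case we put each job $j$ on a machine attaining $p_j:=\min_ip_{ij}$. Since
\[
\min\{p_jw_{j'},\,p_{j'}w_j\}\le\sqrt{p_jw_j\cdot p_{j'}w_{j'}}\le\tfrac12(p_jw_j+p_{j'}w_{j'}),
\]
formula \eqref{equ:cost} shows that this assignment costs at most $n\sum_jp_jw_j\le n\cdot\opt$. The overall expected cost is thus at most $\big(\frac97(1+\eta)+\eta\big)\opt\le(\frac97+\epsilon)\,\opt$.
\end{proof}

\section{Discussions}\label{sec:discuss}

We obtained a $(9/7+\epsilon)$-approximation from one property of the rounding: a prefix moves in the same way as a single edge. We chose the constants to keep the arithmetic short, for instance by using a common $\lambda$ for $A_1$, $A_2$ and $A_3$, and we do not claim that $9/7$ is tight for Algorithm~\ref{alg:round}. It would be interesting to determine its exact ratio, to derandomize it, and to decide whether the ratio $\frac{1+\sqrt2}{2}+\epsilon$ of \cite{KST17} can be reached for general Smith ratios.

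Like \cite{Li25,TX26}, we need the weights to be independent of the machines. This is what allows one step size $\delta$ to cancel both at a job and on a machine. We leave open whether a similarly simple procedure works for machine-dependent weights $w_{ij}$, the setting of \cite{Har24,HLRV26}.

\end{document}
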